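\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\mc}{\mathcal}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}

\title[Marked boundary rigidity in the uniform topology]{Marked boundary rigidity in the uniform topology under hyperbolic trapping assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
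Consider a compact manifold with strictly convex boundary, no conjugate points and a hyperbolic trapped set, whose X-ray transform is injective on solenoidal $2$-tensors. We show that the marked boundary distance determines its metric within a $\mc C^0$-neighborhood. We also prove a volume comparison theorem under a weaker, one-sided closeness assumption. It implies that, in every dimension, metrics $\mc C^2$-close to a hyperbolic metric with strictly convex boundary are \emph{globally} marked boundary rigid among metrics of Anosov type.
\end{abstract}

\maketitle

All manifolds and metrics below are smooth. Only the norms used to compare them are weak.

\section{Introduction}

Let $(M,g)$ be a compact connected manifold of dimension $n\geq 2$ with nonempty boundary. Its \emph{marked boundary distance} $d_g$ records the least length of a path in each homotopy class of paths between two boundary points. Equivalently, $d_g$ is the restriction to $\partial\wt M\times\partial\wt M$ of the distance $\wt d_g$ of the universal cover. The metric is \emph{of Anosov type} if the boundary is strictly convex, there are no conjugate points, and the trapped set is hyperbolic. It is conjectured that two such metrics with the same marked boundary distance differ by a diffeomorphism fixing the boundary pointwise \cite[Conjecture 1.6]{CGL24}. When nothing is trapped the manifold is \emph{simple}, and this is Michel's conjecture \cite{Mic81}.

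For oriented surfaces the conjecture is a theorem of Erchenko--Lefeuvre \cite{EL23}, which followed the work of Pestov--Uhlmann \cite{PU05} and Guillarmou--Mazzucchelli \cite{GM18}. In higher dimensions it is open even for simple manifolds (see \cite{Yi26} for a recent account). For these, Stefanov--Uhlmann--Vasy \cite{SUV21} proved rigidity under a convex foliation condition. Burago--Ivanov \cite{BI10,BI13} and Ruan \cite{Rua22} proved it near Euclidean, hyperbolic and negatively curved symmetric metrics. Local rigidity of simple metrics was obtained by Croke--Dairbekov--Sharafutdinov \cite{CDS00} and Stefanov--Uhlmann \cite{SU05}, and local monotonicity of the volume by Ivanov \cite{Iva13}.

With trapping, the closest result to ours is due to Lefeuvre \cite{Lef20}. Assuming solenoidal injectivity of the X-ray transform, he proved rigidity in a $\mc C^{N,\alpha}$-neighborhood of $g$, where $N=\lfloor\frac{n+1}{2}\rfloor+1$. Ceki\'c--Guillarmou--Lefeuvre \cite{CGL24} proved a local theorem for the unmarked lens data. All these local results require derivatives of the difference of the metrics to be small. We show that, for the marked problem, no derivative is needed. In negative curvature our results read as follows.

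\begin{theorem}\label{th0}
Let $(M,g_0)$ be a compact connected manifold with strictly convex boundary and negative curvature. There is $\eps>0$ with the following properties.
\begin{enumerate}
\item If $\|g'-g_0\|_{\mc C^0}<\eps$ and $d_{g'}=d_{g_0}$, then $g'=\phi^*g_0$ for a smooth diffeomorphism $\phi$ with $\phi|_{\partial M}=\mathrm{id}$.
\item Suppose that $g_0$ has constant curvature and $\|g-g_0\|_{\mc C^2}<\eps$. Then every metric $g'$ of Anosov type with $d_{g'}=d_g$, whether close to $g$ or not, is $\phi^*g$ for such a diffeomorphism.
\end{enumerate}
\end{theorem}

The general statements are in \S\ref{ssect:main}. To our knowledge, the $\mc C^0$ result is new even near general simple metrics with injective X-ray transform.

The proof in \cite{Lef20} uses the solenoidal gauge and an interpolation inequality, and both cost derivatives. We fix the gauge instead with a barycenter map $P$, which is merely Lipschitz and may fail to be injective. A Jacobian inequality bounds the failure of $P$ to be an isometry by the difference of the volumes, plus finitely many moments of a difference of distance functions. Up to a negligible error, these moments depend compactly on a tensor which almost lies in the kernel of the X-ray transform. A blow-up argument then shows that they can be absorbed.

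Several ingredients are borrowed. The use of distance functions and barycenters goes back to Besson--Courtois--Gallot \cite{BCG95} and Burago--Ivanov. The cancellation in Lemma \ref{lem:stokes} is a form of the minimality property found in \cite{BI13}, and the map $F$ of \S\ref{ssect:hyp} is the hyperbolic projection of that paper. The blow-up at the scale of the excess is modelled on De Giorgi's regularity theory for minimal surfaces. Lemma \ref{lem:kernel} follows arguments of \cite{SU05,Gui17,Lef20}.

\subsection{Preliminaries}

We write $\varphi_t$ for the geodesic flow on the unit tangent bundle $SM$, $X$ for its generator and $l_+$ for the forward exit time. The Liouville measure $\mu$ is normalized so that $\mu(SM)=\vol(g)$. The trapped set consists of the vectors whose orbit never leaves $SM$ in either time direction. It is \emph{hyperbolic} if over it $T(SM)$ splits continuously and invariantly as $\R X\oplus E_s\oplus E_u$, with $E_s$ and $E_u$ uniformly exponentially contracted in the future and in the past respectively. Negatively curved metrics with strictly convex boundary are of Anosov type.

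We use the following facts about metrics of Anosov type. They hold in every dimension, see \cite[\S1]{Lef20}.
\begin{itemize}
\item[(P1)] The vectors trapped in the past or in the future form a null set, both in $SM$ and in $\partial SM$ \cite[Proposition 2.4]{Gui17}.
\item[(P2)] Two points of $\wt M$ are joined by exactly one geodesic. It is minimizing and depends smoothly on its endpoints \cite[Lemma 2.2]{GM18}.
\item[(P3)] $M$ lies in the interior of a manifold $M_e$ of Anosov type, obtained by adding a collar foliated by strictly convex hypersurfaces \cite[\S2]{Gui17}.
\item[(P4)] Being of Anosov type is a $\mc C^2$-open condition \cite[Proposition 2.1]{GM18}.
\end{itemize}

\subsection{The X-ray transform}

For a symmetric $m$-tensor $f$, the function $I_mf$ assigns to each geodesic $\gamma$ joining two boundary points the integral $\int f(\dot\gamma,\dots,\dot\gamma)\,dt$. The map $I_m:L^p\to L^q$ is bounded for $1<q<p<\infty$ \cite[\S2.2]{Lef20}. Let $D$ be the symmetrized covariant derivative and $D^*$ its formal adjoint. We say that $I_2$ is \emph{$s$-injective} if every smooth $f$ with $I_2f=0$ equals $Dp$ for a smooth $1$-form $p$ vanishing on $\partial M$.

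\subsection{The normal operator}

Let $\Pi_m=I_m^*I_m$, computed on $M_e$. Our microlocal input is the following result of Guillarmou.

\begin{proposition}[{\cite[Propositions 5.7 and 5.9]{Gui17}}]\label{prop:gui}
The operators $\Pi_0$ and $\Pi_2$ are pseudodifferential of order $-1$ on $M_e^\circ$, and $\Pi_2$ is elliptic on $\ker D^*$. In particular, if $q\in L^2$ has compact support in $M_e^\circ$, $D^*q$ is smooth and $\Pi_2q=0$, then $q$ is smooth.
\end{proposition}

\subsection{Main results}\label{ssect:main}

\begin{theorem}\label{th1}
Let $(M,g)$ be of Anosov type, with $I_2$ $s$-injective. There is $\eps>0$ such that every metric $g'$ with $d_{g'}=d_g$ and $\|g'-g\|_{\mc C^0}<\eps$ is of the form $\phi^*g$, where $\phi$ is a smooth diffeomorphism of $M$ and $\phi|_{\partial M}=\mathrm{id}$.
\end{theorem}

Nothing is assumed about the convexity, conjugate points or trapped set of $g'$. In this theorem and the next, $s$-injectivity may be assumed on an extension of $M$ instead of on $M$, as it is in \cite{Lef20}.

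The next result does not ask the metrics to be close as tensors. We denote by $\dist_g$ the ordinary distance on $M$.

\begin{theorem}\label{th2}
Let $(M,g_0)$ be of Anosov type, with $I_2$ $s$-injective. There is $\eps>0$ such that the following holds. Let $g,g'$ be metrics with $\|g-g_0\|_{\mc C^2}\leq\eps$ and $d_{g'}\geq d_g$. Suppose that some continuous map $\iota:M\to M$, homotopic to the identity relative to $\partial M$, satisfies
\be\label{eq:close}
\dist_g(\iota y,\iota z)\leq \dist_{g'}(y,z)+\eps\qquad\text{for all }y,z\in M.
\ee
Then $\vol(g')\geq\vol(g)$. Equality holds only if $g'=\phi^*g$ for a smooth diffeomorphism $\phi$ with $\phi|_{\partial M}=\mathrm{id}$.
\end{theorem}

For example, \eqref{eq:close} holds with $\iota=\mathrm{id}$ if $g'\geq(1-\eps')g$ with $\eps'$ small. No upper bound on $g'$ is needed. Two metrics of Anosov type with the same marked boundary distance have the same volume (Lemma \ref{lem:lens}), so we obtain:

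\begin{corollary}\label{cor}
In the setting of Theorem \ref{th2}, if $g'$ is of Anosov type and $d_{g'}=d_g$, then $g'=\phi^*g$ with $\phi|_{\partial M}=\mathrm{id}$.
\end{corollary}

Near a hyperbolic metric, condition \eqref{eq:close} turns out to be automatic.

\begin{theorem}\label{th3}
Let $(M,g_0)$ have curvature $-1$ and strictly convex boundary. There is $\eps>0$ such that, if $\|g-g_0\|_{\mc C^2}<\eps$, then every metric $g'$ of Anosov type with $d_{g'}=d_g$ is of the form $\phi^*g$ with $\phi|_{\partial M}=\mathrm{id}$.
\end{theorem}

The transform $I_2$ is $s$-injective for metrics of Anosov type with nonpositive curvature \cite{Gui17}, and for generic simple metrics \cite{SU05}. Theorems \ref{th1} and \ref{th2} are therefore unconditional in these cases, and Theorem \ref{th0} follows.

\subsection{What remains open}

We do not prove the full conjecture. For $n\geq3$, $s$-injectivity remains a hypothesis in general, and we obtain \eqref{eq:close} from the boundary data only near constant curvature.

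\section{Technical tools}

Fix $g_0$ as in Theorem \ref{th2} and an extension $M_e$. Metrics $g$ close to $g_0$ are extended to $M_e$ by applying a fixed extension operator, bounded in $\mc C^2$, to $g-g_0$. A triple $(g,g',\iota)$ satisfying the hypotheses of Theorem \ref{th2} is called \emph{$\eps$-admissible}.

Constants $C_n$ and $c_n$, and those implied by $O_n$, depend only on $n$. We fix a number $\delta>0$, small in terms of $n$ alone. Constants $C$ may also depend on $(M_e,g_0)$ and $\delta$, and $\eps$ is small in terms of all these. We identify objects on $M$ with their lifts to $\wt M$. Matrix norms are Hilbert--Schmidt norms, and $p\otimes q$ is the map $Y\mapsto\langle q,Y\rangle p$.

\subsection{Coordinates on the unit tangent bundle}

Let $\Sigma=\partial\wt M_e$, with the area measure $ds$ of $g_0$. For $s\in\Sigma$ and $x\in\wt M_e^\circ$, put
\[
u_s(x)=\wt d_g(s,x),\qquad v=v(x,s)=\nabla u_s(x).
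\]
By (P2), the map $(x,s)\mapsto(x,v)$ identifies
\[
\mc Y=(\wt M_e^\circ\times\Sigma)/\pi_1(M)
\]
with the set of vectors of $SM_e^\circ$ which are not trapped in the past. The manifold $\mc Y$ does not depend on $g$. In these coordinates $X=\nabla u_s$ acts on the variable $x$. The normalized measure on the unit sphere at $x$ becomes $dm_x=\rho(x,s)\,ds$, with $\rho$ smooth and positive. Liouville's theorem says that the $(n-1)$-form
\[
\Omega_s=\rho(\cdot,s)\star du_s
\]
is closed on $\wt M_e^\circ$.

Let $\ell(x,s)\in(0,\infty]$ be the total length of the geodesic of $M_e$ tangent to $v$. This function is continuous, flow-invariant and smooth where it is finite, and $u_s(x)\leq\ell(x,s)$. When $g\to g_0$ in $\mc C^2$, the geodesic flows converge in $\mc C^1$ on compact sets. Hence $u,v,\rho$ converge locally uniformly to the objects $u_0,v_0,\rho_0$ of $g_0$, and so does $\ell$ on $\{\ell_0<\infty\}$.

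\begin{lemma}\label{lem:tail}
For every $x\in M_e^\circ$ we have $m_x(\{\ell<\infty\})=1$.
\end{lemma}

\begin{proof}
Let $f\in\mc C_c^\infty(M_e^\circ)$ be nonnegative and equal to $1$ on $M$. Let $\bar f(x)\in[0,\infty]$ be the average, over all directions at $x$, of the integral of $f$ along the corresponding geodesic. This function is an increasing limit of continuous functions, so it is lower semicontinuous. It agrees almost everywhere with a multiple $c\,\Pi_0f$, which is smooth by Proposition \ref{prop:gui}. The set $\{\bar f>c\,\Pi_0f\}$ is open and null, hence empty. Thus $\bar f(x)<\infty$ for every $x$. A geodesic of infinite length spends an infinite time in $M$, and the lemma follows.
\end{proof}

In particular $n\int v\otimes v\,dm_x=\Id$. Fix a compact neighborhood $M_1\subset M_e^\circ$ of $M$ and a function $\chi_1\in\mc C_c^\infty(M_e^\circ)$ equal to $1$ near $M_1$. Fix also a smooth nonincreasing function $\chi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty]$. Define
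\[
\omega(x,s)=n\,\chi_1(x)\,\chi(\ell_0/T)\,\rho_0\,v_0\in T_x\wt M_e.
\]
This is smooth, has compact support in $\mc Y$, and does not depend on $g$. By Lemma \ref{lem:tail} and Dini's theorem, $\int\chi(\ell_0/T)\rho_0\,ds\to1$ uniformly on $M_1$ as $T\to\infty$. We may therefore fix $T$ so that, for all $g$ close to $g_0$ and all $x\in M_1$,
\be\label{eq:omega}
\int_\Sigma|\omega/\rho-nv|^2\,dm_x\leq\delta^2 .
\ee
It follows that $L(x):=\int\omega\otimes du_s\,ds$ satisfies $|L-\Id|\leq\delta$ on $M_1$.

\subsection{Lens data}

An inward unit vector at $p\in\partial\wt M$ is determined by its \emph{tangential covector} $\alpha\in T_p^*\partial\wt M$, which satisfies $|\alpha|<1$. Objects attached to $g'$ carry a prime. The following lemma is classical when $g'$ is also of Anosov type, see \cite[\S2]{GM18}.

\begin{lemma}\label{lem:lens}
Let $g$ be of Anosov type and let $g'$ be any metric with $d_{g'}=d_g$.
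\begin{enumerate}
\item The two metrics agree on $T\partial M$, and $\partial M$ is strictly convex for $g'$.
\item If the $g$-geodesic with data $(p,\alpha)$ leaves $\wt M$ at $q$, then the $g'$-geodesic with data $(p,\alpha)$ is a shortest path from $p$ to $q$.
\item The set $\mc N\subset S'M$ swept out by these $g'$-geodesics satisfies $\mu'(\mc N)=\vol(g)$. If $g'$ is of Anosov type, then $\vol(g')=\vol(g)$ and $\mu'(l'_+>t)=\mu(l_+>t)$ for all $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
The metric on $T\partial M$ is read off from $d_g$ near the diagonal. By strict convexity of $g$, the triangle inequality for $d_g$ is strict for three distinct boundary points. So a $g'$-shortest path $c$ from $p$ to $q$ meets the boundary only at its ends, and is a geodesic.

The function $d_g(\cdot,q)$ is smooth near $p$, with differential $-\alpha$ at $p$. If $\dot c(0)$ were tangent to the boundary, this function would decrease at unit rate in the direction $\dot c(0)$, which contradicts $|\alpha|<1$. Hence $c$ is transverse at $p$, and the first variation formula shows that its tangential covector is $\alpha$. This proves (2).

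Now let $Y\in T_p\partial\wt M$ be a unit vector, and take $\alpha$ dual to $(\cos\theta)Y$ with $\theta>0$ small. The $g$-geodesic exits after a time $O(\theta)$, hence so does the $g'$-geodesic. The distance of the latter to the boundary at time $t$ is
\[
t\sin\theta-\tfrac12\mathrm{II}'(Y,Y)t^2+O(\theta t^2+t^3).
\]
This forces $\mathrm{II}'(Y,Y)>0$, and (1) follows.

For both metrics the Liouville measure is $c_n\,dp\,d\alpha\,dt$ in the flow coordinates $(p,\alpha,t)$, by Santal\'o's formula. Thus (3) follows from (2) and (P1).
\end{proof}

\subsection{Reduction of the problem}

Let $(g,g',\iota)$ be $\eps$-admissible. From now on $dy$ and $|\cdot|$ denote the $g'$-volume on $M$, and
\[
\mc V=\vol(g')-\vol(g).
\]
Lift $\iota$ to the equivariant map of $\wt M$ which fixes $\partial\wt M$. Choose $r>0$, uniform in $g$, so that $8r$ is less than the length of any noncontractible loop of $(M,g)$. By \eqref{eq:close}, $\iota$ sends a path of $g'$-length at most $r$ into a $g$-ball of radius $2r$, and such a ball lifts isometrically. Cutting an arbitrary path into such pieces gives
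\be\label{eq:lift}
\wt d_g(\iota y,\iota z)\leq(1+\eta)\,\wt d_{g'}(y,z)+\eta,\qquad\eta=C\eps .
\ee

Put $R=\eta^{-1/2}$ and $\kappa=\eta(R+2)$, so that $R\to\infty$ and $\kappa\to0$ as $\eps\to0$. For $y\in\wt M$ define
\begin{align*}
u_s^+(y)&=\inf_{p\in\partial\wt M}\big(u_s(p)+\wt d_{g'}(p,y)\big),\\
u_s'(y)&=\min\Big\{u_s^+(y),\ \kappa+\inf_{z\in\wt M}\big(u_s(\iota z)+\wt d_{g'}(z,y)\big)\Big\}.
\end{align*}
Both families are equivariant, continuous in $s$, and $1$-Lipschitz in $y$ for $g'$. Since $d_{g'}\geq d_g$, we have $u_s^+=u_s$ on $\partial\wt M$. By \eqref{eq:lift}, for all $y,z$,
\[
u_s(\iota z)+\wt d_{g'}(z,y)\geq u_s(\iota y)-\eta\big(1+u_s(\iota y)\big).
\]
Consequently, whenever $u_s(\iota y)\leq R+1$,
\be\label{eq:uprime}
|u_s'(y)-u_s(\iota y)|\leq\kappa,\qquad\text{and }\ u_s'(y)=u_s(y)\ \text{ if }y\in\partial\wt M.
\ee
We use no other property of $u'_s$. If $\iota=\mathrm{id}$ and the two metrics are $(1+\eta)$-bi-Lipschitz, then $(1+\eta)^{-1}u_s\leq u_s^+\leq(1+\eta)u_s$. In that case $u_s^+$ itself satisfies \eqref{eq:uprime}, and we are free to take $u_s'=u_s^+$.

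\begin{lemma}\label{lem:gauge}
There is a Lipschitz map $P:M\to M_1$, homotopic to the inclusion relative to $\partial M$ and $C\kappa$-close to $\iota$, such that $w_s:=u_s'-u_s\circ P$ satisfies
\be\label{eq:gauge}
\int_\Sigma w_s(y)\,\omega(Py,s)\,ds=0,\qquad |w_s(y)|\leq C\kappa\ \text{ if }\ell(Py,s)\leq R.
\ee
Let $\nabla$ be the Levi-Civita connection of $g_0$ in the variable $x$, and put
\[
a(y)=\int_\Sigma w_s(y)\,\nabla\omega(Py,s)\,ds.
\]
Then $|a|\leq C\kappa$, and almost everywhere
\be\label{eq:dP}
(L(Py)-a)\,dP=\int_\Sigma\omega(Py,s)\otimes du_s'\,ds .
\ee
\end{lemma}

\begin{proof}
Let $G(x,y)=\int(u_s'(y)-u_s(x))\,\omega(x,s)\,ds$. Then
\[
\nabla_xG=-L(x)+\int(u_s'(y)-u_s(x))\,\nabla\omega(x,s)\,ds .
\]
Work in $g_0$-normal coordinates on the ball of radius $r_1$ about $\iota y$. By \eqref{eq:uprime}, we have $|G(\iota y,y)|\leq C\kappa$ and $|\partial_xG+\Id|\leq C_n\delta+C(\kappa+r_1)$ on this ball. Fix $r_1$ small. For small $\eps$, the map $x\mapsto x+G(x,y)$ is then a $\frac12$-contraction of the ball into itself.

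Let $Py$ be its fixed point. It lies within $C\kappa$ of $\iota y$. By uniqueness, $P$ is equivariant and fixes $\partial\wt M$. It is Lipschitz because $G$ is Lipschitz in $y$, and short geodesics give a homotopy from $P$ to $\iota$. The bounds on $w$ and $a$ follow from \eqref{eq:uprime}.

By the theorems of Rademacher and Fubini, for almost every $y$ the map $P$ and almost all the functions $u_s'$ are differentiable at $y$. At such a point we differentiate $G(Py,y)=0$ under the integral sign, which gives \eqref{eq:dP}.
\end{proof}

Until the end of this subsection, $v,m,\ell,L$ are evaluated at $x=Py$. Put
\[
\tau=\chi(\ell/R),\qquad \zeta=\tau\nabla'u_s'+(1-\tau)\nabla'u_s^+,\qquad B(y)=n\int v\otimes\zeta\,dm .
\]
Then $|\zeta|_{g'}\leq1$, and $B$ maps $T_y\wt M$ to $T_{Py}\wt M_e$. Orient $\wt M_e$. Among the orientation-preserving isometries from $(T_y\wt M,g')$ to $(T_{Py}\wt M_e,g)$, choose $O=O(y)$ maximizing $\tr(BO^{-1})$, measurably and equivariantly. Define $\xi,K,H$ and $\Theta$ by
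\[
O\zeta=v+\xi,\qquad B=(\Id+K)O,\qquad dP=(\Id+H)O,\qquad\Theta=-\tfrac1n\tr K .
\]
Thus $K=n\int v\otimes\xi\,dm$, and $K$ is symmetric by maximality. The quantity to be estimated is the \emph{excess}
\[
E=\int_M\big(\Theta+|a|^2\big)\,dy .
\]

\begin{lemma}\label{lem:point}
Almost everywhere, $0\leq\Theta\leq1$ and
\begin{gather}
\int|\langle v,\xi\rangle|\,dm=\Theta,\qquad\int|\xi|^2dm\leq2\Theta,\qquad|K|\leq C_n\sqrt\Theta,\label{eq:xi}\\
\det(\Id+K)\leq1-\Theta,\qquad|H-K|\leq C_n\big(\delta\sqrt\Theta+|a|\big).\label{eq:HK}
\end{gather}
\end{lemma}

\begin{proof}
We have $\Theta=-\int\langle v,\xi\rangle\,dm$ and $|\xi|^2+2\langle v,\xi\rangle=|\zeta|^2-1\leq0$. This gives \eqref{eq:xi}. The average of $\tr(BO^{-1})$ over all admissible $O$ is zero, so its maximum $n(1-\Theta)$ is nonnegative.

If $\det B\leq0$, the determinant bound is now clear. Otherwise $\Id+K$ is positive definite, by the polar decomposition. The inequality of arithmetic and geometric means then gives $\det(\Id+K)\leq(1-\Theta)^n\leq1-\Theta$.

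On the support of $\omega$ we have $\tau=1$. So \eqref{eq:dP} reads $(L-a)H=a+K'$, where $K'=\int\omega\otimes\xi\,ds$. By \eqref{eq:omega}, $|K'-K|\leq\delta\sqrt{2\Theta}$. Since $|(L-a)^{-1}-\Id|\leq C_n(\delta+|a|)$, the last bound follows.
\end{proof}

In particular $|H|\leq C_n$ and $\int_M|H|^2dy\leq C_nE$. Write $J=\det dP$, and let $\adj$ denote the adjugate. Since $P$ is homotopic to the inclusion relative to the boundary, it has degree $1$ over $M^\circ$ and degree $0$ outside $M$. Hence
\be\label{eq:degree}
\int_MJ\,dy=\vol(g).
\ee

\begin{lemma}\label{lem:stokes}
If $\psi\in\mc C^\infty(\mc Y)$ is supported in $\{\ell\leq R\}$, then
\be\label{eq:stokes}
\int_M\int_\Sigma\Big(\psi\;dw_s\big(\adj(dP)v\big)+J\,w_s\,X\psi\Big)\,dm\,dy=0,
\ee
where $\psi$ and $X\psi$ are evaluated at $(Py,s)$. Moreover,
\be\label{eq:null}
\int_M\tr\big(\adj(\Id+H)(K-H)\big)\,dy=0 .
\ee
\end{lemma}

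\begin{proof}
Fix $s$. The form $w_s\,P^*(\psi\Omega_s)$ has compact support in $\wt M$, because $P$ is proper. By \eqref{eq:uprime}, $w_s$ vanishes at the boundary points of this support. Exterior differentiation commutes with Lipschitz pullbacks, and $d(\psi\Omega_s)=(X\psi)\rho\,d\!\vol_g$. Stokes' theorem therefore gives
\[
\int_{\wt M}\Big(\psi\;dw_s\big(\adj(dP)v\big)+J\,w_s\,X\psi\Big)\rho\,dy=0 .
\]
Integrate over $s$ in a fundamental domain of $\Sigma$. The integrand is invariant under the diagonal action of $\pi_1(M)$, so we may instead let $y$ range over a fundamental domain and $s$ over all of $\Sigma$. This is \eqref{eq:stokes}.

The function $w_s^+=u_s^+-u_s\circ P$ vanishes on all of $\partial\wt M$. So the same identity holds for $w^+$, whenever $\ell$ is bounded on the support of $\psi$. Add the identity for $w$ with $\psi=\chi(\ell/R)$ to the identity for $w^+$ with $\psi=\chi(\ell/j)(1-\chi(\ell/R))$. In both cases $X\psi=0$. Let $j\to\infty$, using Lemma \ref{lem:tail} and dominated convergence. We have
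\be\label{eq:dw}
\big(\tau\,dw_s+(1-\tau)\,dw_s^+\big)\big(\adj(dP)v\big)=\big\langle\xi-H^{\top}v,\ \adj(\Id+H)v\big\rangle .
\ee
The $m$-integral of the right-hand side is $\frac1n\tr(\adj(\Id+H)(K-H))$, which proves \eqref{eq:null}.
\end{proof}

\begin{lemma}\label{lem:vol}
We have $E\leq2\mc V+C_n\int_M|a|^2dy$ and $\mc V\leq C_nE$.
\end{lemma}

\begin{proof}
By Taylor's formula,
\[
\det(\Id+K)=J+\tr\big(\adj(\Id+H)(K-H)\big)+O_n(|K-H|^2).
\]
Integrating, and using \eqref{eq:degree}, \eqref{eq:null} and \eqref{eq:HK}, we get
\[
\mc V=\int_M\big(1-\det(\Id+K)\big)dy+O_n\Big(\int_M\big(\delta^2\Theta+|a|^2\big)dy\Big).
\]
By Lemma \ref{lem:point}, $\Theta\leq1-\det(\Id+K)\leq C_n\Theta$. Both claims follow, since $\delta$ is small.
\end{proof}

\begin{lemma}\label{lem:zero}
If $E=0$, then $P$ is a smooth diffeomorphism of $M$ and $g'=P^*g$.
\end{lemma}

\begin{proof}
Here $H=0$, so $dP$ is almost everywhere an orientation-preserving isometry. For $f\in\mc C^\infty(M_e)$ we get $\star'd(f\circ P)=P^*\star df$. Hence $\Delta_{g'}(f\circ P)=(\Delta_gf)\circ P$ weakly, with smooth boundary values. Apply this to the coordinates of an embedding of $M_e$ in a Euclidean space. Schauder estimates then show inductively that $P$ is smooth up to the boundary.

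So $P$ is a local isometry with $J=1$. By the value of the degree, points outside $M$ have no preimage and points of $M^\circ$ have exactly one. Since $P$ is open on $M^\circ$, it maps $M^\circ$ into $M^\circ$. It is the identity on $\partial M$, so it is a diffeomorphism of $M$.
\end{proof}

\subsection{Functional estimates}

It remains to show that $\int|a|^2$ is small compared with $E$. Tensors on $M$ are extended by zero to $M_e$.

\begin{lemma}\label{lem:kernel}
For the metric $g_0$, if $h\in L^2(M)$ is a symmetric $2$-tensor with $I_2h=0$ almost everywhere, then $h=Dp$ with $p\in H_0^1(M)$.
\end{lemma}

\begin{proof}
Solve $D^*Dp_1=D^*h$ with $p_1\in H_0^1(M_e)$ \cite[Theorem 3.3.2]{Sha94}. By elliptic regularity, $p_1$ is smooth on $M_e^\circ\setminus M$. Put $p_2=\chi_1p_1$ and $q=h-Dp_2$. Then $q$ has compact support, $D^*q$ is smooth, and the X-ray transform of $q$ on $M_e$ vanishes almost everywhere. By Proposition \ref{prop:gui}, $q$ is smooth.

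On $M_e\setminus M$ we have $Dp_2=-q$. We also have the identity
\[
\nabla_i\nabla_j(p_2)_k=\nabla_i(Dp_2)_{jk}+\nabla_j(Dp_2)_{ik}-\nabla_k(Dp_2)_{ij}+(\text{curvature terms linear in }p_2).
\]
By induction, $p_2$ lies in every Sobolev space of $M_e\setminus M$, so it is smooth there up to $\partial M$. Let $p_3$ be a smooth extension of this restriction to $M_e$. Then $p_2-p_3\in H_0^1(M)$, and $f=h-D(p_2-p_3)=q+Dp_3$ is smooth, supported in $M$, and satisfies $I_2f=0$. By $s$-injectivity, $f=Dp_4$ with $p_4|_{\partial M}=0$, and we are done.

If $s$-injectivity is assumed on an extension instead, then $p_4$ vanishes on the outer boundary and is a Killing form on the collar. So it vanishes on the collar, and we conclude in the same way.
\end{proof}

For a symmetric $2$-tensor $h$ on $M$, let $\mc I_gh(x,s)$ be the integral of $h(\dot\gamma,\dot\gamma)$ along the $g$-geodesic from $s$ to $x$. For a continuous compactly supported function $b$ on $\mc Y$, possibly tensor-valued, put
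\[
\mc A_{g,b}h(x)=\int_\Sigma b(x,s)\,\mc I_gh(x,s)\,ds .
\]

\begin{lemma}\label{lem:compact}
The operator $\mc A_{g,b}:L^2(M)\to L^2(M_e)$ is compact, and it converges in norm to $\mc A_{g_0,b}$ as $g\to g_0$ in $\mc C^2$.
\end{lemma}

\begin{proof}
Use polar coordinates centered at $x\in\wt M_e^\circ$, which are global by (P2). Up to a constant, the kernel of $\mc A_{g,b}$ at $(x,x')$ is $(b/\rho)\,\dot\gamma\otimes\dot\gamma$ divided by the Jacobian of these coordinates. Here $\gamma$ is the ray from $x$ through $x'$, the factor $b/\rho$ is evaluated at the exit point of $\gamma$, and this factor is zero if $\gamma$ is trapped.

Since $b$ has compact support, the kernel vanishes when $\wt d_g(x,x')$ is large, and is $O(\wt d_g(x,x')^{1-n})$ uniformly in $g$. Off the diagonal it is continuous in $(g,x,x')$. By Schur's test, the part of the kernel near the diagonal contributes uniformly little to the norm. The remaining part is continuous and converges uniformly.
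\end{proof}

The next lemma transfers $w$ and $H$ to the target of $P$. There they solve a linear transport equation, with an error of order $E$ in $L^1$.

\begin{lemma}\label{lem:transport}
There is a set $\mc G\subset M$ with $|M\setminus\mc G|\leq CE$, on which $P$ is injective, takes its values in $M$, and satisfies $\frac12\leq J\leq2$. For $y\in\mc G$ put
\[
h_{Py}(Y,Y)=g(H(y)Y,Y),\qquad W(Py,s)=w_s(y)\ \text{ if }\ell(Py,s)<R,
\]
and let $h$ and $W$ vanish elsewhere. Then $\|h\|_{L^2}^2\leq CE$, and for $1\leq t\leq R/2$,
\be\label{eq:transport}
\int_{\{\ell<t\}}|W+\mc I_gh|\,d\mu\leq C\,t\,E .
\ee
\end{lemma}

\begin{proof}
Choose $c_n$ so that $|H|\leq c_n$ implies $\frac12\leq J\leq2$. Let $\mc B$ be the set where $|H|>c_n$ or $H$ is undefined. Then $|\mc B|\leq CE$.

Let $N_\pm(x)$ count the preimages of $x$ at which $\pm J>0$. Outside a null set of points $x$, these are all the preimages, and $N_+-N_-=\mathbf 1_M$. Let $Z$ be the union of this null set with $\{N_-\geq1\}$. By the area formula,
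\[
|P^{-1}(Z)\setminus\mc B|\leq2\int_ZN_+\leq4\int N_-=4\int_{\{J<0\}}|J|\,dy\leq C|\mc B| .
\]
So $\mc G=M\setminus(\mc B\cup P^{-1}(Z))$ has the required properties. The bound on $h$ follows from $\int|H|^2\leq C_nE$.

Let $f\in\mc C_c^\infty(\{\ell<t\})$ with $|f|\leq1$, and put $\psi(z)=-\int_0^{l_+(z)}f(\varphi_{t'}z)\,dt'$, the exit time being that of $M_e$. Then $\psi$ is smooth and supported in $\{\ell<t\}$, with $X\psi=f$ and $|\psi|\leq t$. On its support $\tau=1$, so \eqref{eq:dw} gives
\[
dw_s\big(\adj(dP)v\big)=-\langle Hv,v\rangle+O_n\big(|\langle v,\xi\rangle|+|\xi|^2+|H|^2\big).
\]
By \eqref{eq:xi}, the remainder has integral $O(E)$. Thus \eqref{eq:stokes} becomes
\[
\int_M\int_\Sigma J\,w_s\,f\,dm\,dy=\int_M\int_\Sigma\psi\,\langle Hv,v\rangle\,dm\,dy+O(tE).
\]
Both integrands are bounded by $Ct$, so restricting to $\mc G$ costs $O(tE)$. Inserting the factor $J=1+O(|H|)$ on the right also costs $O(tE)$. We now change variables by $P$, and then use the invariance of $\mu$:
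\[
\int Wf\,d\mu=\int\psi\,h(v,v)\,d\mu+O(tE)=-\int f\,\mc I_gh\,d\mu+O(tE).
\]
Taking the supremum over $f$ proves \eqref{eq:transport}.
\end{proof}

\begin{proposition}\label{prop:key}
Consider a sequence of $\eps_k$-admissible triples with $\eps_k\to0$ and $0<E_k\to0$. Then $\int_M|a_k|^2dy=o(E_k)$.
\end{proposition}

\begin{proof}
The tensors $\hat h_k=h_k/\sqrt{E_k}$ are bounded in $L^2(M)$. It suffices to treat a subsequence converging weakly, say to $h$. We first show that $h=0$.

Let $b$ have compact support in $\{\ell_0<\infty\}$. For large $k$ this support lies in $\{\ell_k<t\}$ for some fixed $t$. Since $R_k\to\infty$, \eqref{eq:transport} gives
\be\label{eq:moment}
\Big\|\int_\Sigma b\,W_k\,ds+\mc A_{g_k,b}h_k\Big\|_{L^1}\leq C_bE_k .
\ee
Suppose that $\int bW_k\,ds=0$ for all $k$. Dividing \eqref{eq:moment} by $\sqrt{E_k}$ and using Lemma \ref{lem:compact}, we obtain $\mc A_{g_0,b}h=0$.

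This applies to every $b$ supported over $M_e^\circ\setminus M$, where $W_k=0$. Hence $\mc I_{g_0}h=0$ almost everywhere over $M_e^\circ\setminus M$. Once a geodesic has crossed $M$, the value of $\mc I_{g_0}h$ is the full X-ray transform, so $I_2h=0$. By Lemma \ref{lem:kernel}, $h=Dp$ with $p\in H_0^1(M)$.

It also applies to $b=\omega$, by \eqref{eq:gauge}. For $p\in\mc C_c^\infty(M^\circ)$ we have $\mc I_{g_0}Dp=p(v_0)$, so by density
\[
0=\mc A_{g_0,\omega}Dp=L_0\,p^\sharp ,
\]
where $L_0$ is the field $L$ of the metric $g_0$. Since $L_0$ is invertible on $M$, we get $p=0$ and $h=0$.

Now let $\bar a_k=\int W_k\nabla\omega\,ds$. Then $a_k=\bar a_k\circ P_k$ on $\mc G_k$, and $|\bar a_k|\leq C\kappa_k$. By \eqref{eq:moment},
\[
\bar a_k=a_k^{(1)}+a_k^{(2)},\qquad a_k^{(1)}=-\mc A_{g_k,\nabla\omega}h_k,\qquad\|a_k^{(2)}\|_{L^1}\leq CE_k .
\]
Since $\hat h_k\rightharpoonup0$, Lemma \ref{lem:compact} gives $\|a_k^{(1)}\|_{L^2}^2=o(E_k)$. At each point one of the two summands has norm at least $|\bar a_k|/2$, so
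\[
|\bar a_k|^2\leq4|a_k^{(1)}|^2+2|\bar a_k|\,|a_k^{(2)}| .
\]
Therefore $\int_{\mc G_k}|a_k|^2dy\leq o(E_k)+C\kappa_kE_k$. The complement of $\mc G_k$ contributes at most $C\kappa_k^2E_k$.
\end{proof}

\section{End of the proof}

\subsection{Volume comparison}

\begin{proof}[Proof of Theorem \ref{th2}]
We claim that $E\leq3\mc V$ for all $\eps$-admissible triples, if $\eps$ is small. Otherwise there is a sequence with $\eps_k\to0$ and $E_k>3\mc V_k$. Lemma \ref{lem:vol} then gives
\be\label{eq:contra}
0<E_k\leq C_n\int_M|a_k|^2dy .
\ee
Here $E_k\neq0$, because $E_k=0$ would force $\mc V_k\geq0$ by the same lemma. The right-hand side is at most $C\kappa_k^2(\vol(g_k)+E_k)$, so $E_k\to0$. Now \eqref{eq:contra} contradicts Proposition \ref{prop:key}.

Thus $\mc V\geq E/3\geq0$. If $\mc V=0$, Lemma \ref{lem:zero} applies.
\end{proof}

The proof also gives the stability estimate
\[
\int_M|P^*g-g'|_{g'}^2\,dy\leq C_n\big(\vol(g')-\vol(g)\big).
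\]

\subsection{Rigidity in the uniform topology}

Theorem \ref{th1} does not follow directly from Theorem \ref{th2}. The metric $g'$ might have a trapped set of positive measure, and hence a larger volume. To exclude this we need to know that $\Theta$ does not concentrate.

In this subsection $g=g_0$, and $g'_k\to g$ in $\mc C^0$ with $d_{g_k'}=d_g$. We take $\iota=\mathrm{id}$ and $u_s'=u_s^+$, so that $\zeta=\nabla'u_s^+$. We drop the index $k$. Since $\mc V\to0$ and $\sup|a|\to0$, Lemma \ref{lem:vol} shows that $E\to0$.

\begin{lemma}\label{lem:bmo}
For every fixed $\lambda>0$ we have $|\{\Theta>\lambda\}|\leq o(1)\int_M\Theta\,dy$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Let $\bar u_s$ be equal to $u_s^+$ on $\wt M$ and to $u_s$ outside. It is $(1+\eta)$-Lipschitz for $g$. Put $r_0=\frac12\dist_g(M,\partial M_e)$.

\emph{Step 1.} We show that for all $s\in\Sigma$ and $y\in\wt M$ there is a curve $c:[-r_0,r_0]\to\wt M_e$, $(1+\eta)$-Lipschitz for $g$, such that
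\[
c(0)=y,\qquad\bar u_s(c(t))=\bar u_s(y)+t .
\]
The set of pairs $(s,y)$ with this property is closed, so we may assume that $y$ is an interior point.

Suppose first that a $g$-geodesic from $s$ enters $\wt M$ at $p$ and leaves at $q$. By Lemma \ref{lem:lens}, the $g'$-geodesic with the same tangential covector at $p$ reaches $q$ after time $u_s(q)-u_s(p)$. So $u_s^+$ increases along it at unit rate. Prolonging it by the two outer pieces of the $g$-geodesic, we obtain the property at all its points. By (P1) and closedness, the property also holds along the corresponding $g'$-geodesic when the $g$-geodesic enters at $p$ and is trapped.

It remains to see that $y$ lies on one of these $g'$-geodesics. Let $p$ realize the infimum defining $u_s^+(y)$. As $g'$ has strictly convex boundary, a $g'$-shortest path from $p$ to $y$ is a geodesic transverse to the boundary. By the first variation formula, its tangential covector is the restriction of $du_s$. So the $g$-geodesic from $s$ to $p$ is transverse at $p$. If it were leaving $\wt M$ there, having entered at $p_0$, strict convexity would give
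\[
u_s^+(y)=u_s(p_0)+\wt d_{g'}(p_0,p)+\wt d_{g'}(p,y)>u_s(p_0)+\wt d_{g'}(p_0,y)\geq u_s^+(y),
\]
which is absurd. So it enters at $p$, as required.

\emph{Step 2.} We show that, in $g$-normal coordinates at $y\in\wt M$, the mean oscillation of $\nabla\bar u_s$ on the ball of radius $r$ about $y$ tends to $0$ as $(r,\eta)\to0$, uniformly in $s$ and $y$.

Take any sequence of data with $(r,\eta)\to0$, and consider the functions
\[
z\longmapsto r^{-1}\big(\bar u_s(\exp_y(rz))-\bar u_s(y)\big).
\]
A subsequence converges locally uniformly to a $1$-Lipschitz function $U$ on $\R^n$. By Step 1, $U$ increases at unit rate along a whole line: $U(tz_0)=t$ for some unit vector $z_0$. Hence
\[
t-|z-tz_0|\leq U(z)\leq|z+tz_0|-t .
\]
Letting $t\to\infty$ gives $U(z)=\langle z,z_0\rangle$. The gradients converge weakly to $z_0$ and have norm at most $1+o(1)$. So they converge strongly in $L^2$ of the unit ball, which proves the assertion.

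\emph{Step 3.} By Lemma \ref{lem:tail} and Scheff\'e's lemma, $x\mapsto\rho(x,\cdot)v(x,\cdot)$ is continuous with values in $L^1(\Sigma)$. Moreover $P$ tends uniformly to the identity. So, in the same coordinates and for $z$ within distance $r$ of $y$,
\[
B(z)=n\int v(y,s)\otimes\nabla\bar u_s(z)\,dm_y(s)+o(1)\qquad\text{as }(r,\eta)\to0 .
\]
Up to another $o(1)$, the number $\Theta(z)$ is a fixed Lipschitz function of the matrix $B(z)$. By Step 2, for every $\beta>0$ there is $r_\beta>0$ with the following property. For all large $k$, the mean oscillation of $\Theta$ is at most $\beta$ on every $g$-ball of $M$ of radius at most $r_\beta$.

We finish with a stopping argument of John--Nirenberg type. Since $E\to0$, for large $k$ the mean of $\Theta$ on every ball of radius $r_\beta$ is less than $\lambda/2$. Every Lebesgue point with $\Theta>\lambda$ is therefore the center of a smaller ball $\mathbb B$ on which the mean equals $\lambda/2$. For such a ball,
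\[
|\{\Theta>\lambda\}\cap\mathbb B|\leq\frac2\lambda\int_{\mathbb B}\Big|\Theta-\frac\lambda2\Big|\,dy\leq\frac{2\beta}\lambda|\mathbb B|=\frac{4\beta}{\lambda^2}\int_{\mathbb B}\Theta\,dy .
\]
Besicovitch's covering theorem gives $|\{\Theta>\lambda\}|\leq C\beta\lambda^{-2}\int_M\Theta\,dy$. As $\beta$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
If the theorem fails, Lemma \ref{lem:zero} provides a sequence as above with $E>0$. By Proposition \ref{prop:key} and Lemma \ref{lem:bmo},
\be\label{eq:small}
\int_M|a|^2dy=o(E),\qquad|\{\Theta>\delta^2\}|=o(E).
\ee
Let $\mc N$ be the set of Lemma \ref{lem:lens}. Let $\sigma(y)\in[0,1]$ be the measure of its complement in the $g'$-unit sphere at $y$. Then $\int_M\sigma\,dy=\mc V\leq C_nE$.

The map $P$ sends each geodesic of $\mc N$ to a path with the same endpoints in $\wt M_e$. Since $d_{g'}=d_g$, this path is at least as long as the geodesic. Santal\'o's formula and the inequality $t^2-1\geq2(t-1)$ give
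\[
\int_{\mc N}\big(|dP(v')|_g^2-1\big)\,d\mu'\geq0 .
\]
The integrand is $O_n(|H|)$, and its mean over a full sphere is $\frac2n\tr H+\frac1n|H|^2$. Hence
\be\label{eq:reverse}
0\leq\int_M\Big(\frac2n\tr H+\frac1n|H|^2\Big)dy+C_n\int_M|H|\,\sigma\,dy .
\ee
By \eqref{eq:null}, $\big|\int\tr(H-K)\big|\leq C_n\int|H||H-K|$. So replacing $H$ by $K$ in the first integral of \eqref{eq:reverse} costs at most
\[
C_n\int_M(|H|+|K|)\,|H-K|\,dy\leq C_n\int_M\big(\delta\,\Theta+\delta^{-1}|a|^2\big)dy\leq C_n\delta E+o(E).
\]

We now bound $|K|$ more precisely. For symmetric $K$,
\[
\int\big|Kv-\langle Kv,v\rangle v\big|^2dm=\frac{|K|^2}n-\frac{2|K|^2+(\tr K)^2}{n(n+2)}\leq\frac{|K|^2}{n+2}.
\]
In the identity $|K|^2=n\int\langle\xi,Kv\rangle\,dm$, split $Kv$ into its parts orthogonal and parallel to $v$. By \eqref{eq:xi} we obtain $|K|\leq n\sqrt{2\Theta/(n+2)}+n\Theta$. Since $\tr K=-n\Theta$, it follows that
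\[
\frac2n\tr K+\frac1n|K|^2\leq-\frac4{n+2}\,\Theta+C_n\Theta^{3/2}.
\]

Finally, split $M$ according to whether $\Theta\leq\delta^2$. Using $|H|\leq C_n(\sqrt\Theta+|a|)$ and \eqref{eq:small}, we get
\[
\int_M\big(\Theta^{3/2}+|H|\,\sigma\big)dy\leq C_n\big(\delta+\sup|a|\big)E+C_n|\{\Theta>\delta^2\}|\leq C_n\delta E+o(E).
\]
As $\int\Theta\,dy=E+o(E)$, inequality \eqref{eq:reverse} now reads
\[
\frac4{n+2}\,E\leq C_n\delta E+o(E).
\]
This is impossible, since $\delta$ was chosen small in terms of $n$.
\end{proof}

\subsection{Metrics close to a hyperbolic one}\label{ssect:hyp}

We use Croke's inequality \cite[Theorem 11 and Proposition 14]{Cro80}: if all geodesics issued from a ball of radius $r$ are defined and minimizing up to length $2r$, then the ball has volume at least $c_nr^n$.

\begin{proof}[Proof of Theorem \ref{th3}]
Let $g_k\to g_0$ in $\mc C^2$, and let $g_k'$ be of Anosov type with $d_{g_k'}=d_{g_k}$. The transform $I_2$ of $g_0$ is $s$-injective \cite{Gui17}. By Corollary \ref{cor}, it suffices to construct maps $\iota_k$ satisfying \eqref{eq:close} with $\eps_k\to0$.

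After multiplying both metrics by a constant tending to $1$, we may assume that $g_k\geq g_0$. We drop the index $k$. Thus $d_{g'}\geq d_{g_0}$, and $\vol(g')\to\vol(g_0)$ by Lemma \ref{lem:lens}.

\emph{Step 1: the projection.} The developing map identifies $(\wt M,g_0)$ with a closed convex subset of $\HH^n$. We view $\HH^n$ as the hyperboloid in Minkowski space, and write $d_0$ for its distance and $m_x$ for its visual measures. For a future null vector $\theta$, put
\[
b_\theta(x)=\log(-\langle x,\theta\rangle),\qquad b_\theta'(y)=\inf_{p\in\partial\wt M}\big(b_\theta(p)+\wt d_{g'}(p,y)\big).
\]
The function $b'_\theta$ is $1$-Lipschitz for $g'$ and equals the Busemann function $b_\theta$ on $\partial\wt M$. Define
\[
Z(y)=\int e^{-nb_\theta'(y)}\,\theta\,dm_x(\theta),\qquad F=\frac{Z}{\sqrt{-\langle Z,Z\rangle}},
\]
where the integral runs over the vectors $\theta=x+v$ with $v\in S_x\HH^n$. The integrand is homogeneous of degree $1-n$ in $\theta$, so the integral does not depend on $x$. Hence $F:\wt M\to\HH^n$ is equivariant, and it fixes $\partial\wt M$.

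Put $w_\theta=b_\theta'-b_\theta\circ F$, and let $\nu_y$ be the probability measure proportional to $e^{-nw_\theta(y)}m_{Fy}$. We differentiate $Z$, computing with $x=Fy$, where $b_\theta(x)=0$ and $\nabla b_\theta(x)=-v$. This gives, almost everywhere,
\[
dF=n\int\nabla b_\theta\otimes db_\theta'\,d\nu_y .
\]
So $F$ is $n$-Lipschitz. Each $w_\theta$ is $(n+1)$-Lipschitz and vanishes on $\partial\wt M$.

Write $dF=\Lambda O$, where $O$ is an orientation-preserving isometry chosen to maximize $\tr\Lambda$. Put $\xi=O\nabla'b_\theta'-\nabla b_\theta$ and $\mc E=1-\det dF$. As in Lemma \ref{lem:point}, we have $\det\Lambda\leq\frac1n\tr\Lambda\leq1$ and $\int|\xi|^2d\nu_y\leq2\mc E$.

We also have $|\Lambda-\Id|^2\leq C_n\mc E$. This is clear if $\det\Lambda\leq0$. Otherwise the eigenvalues of $\Lambda$ are positive with sum at most $n$, and we use $\log t\leq t-1-c_n(t-1)^2$ on $(0,n]$. Since $O\nabla'w_\theta=\xi-(\Lambda-\Id)\nabla b_\theta$, we obtain
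\be\label{eq:hyp}
\int|dw_\theta|^2\,d\nu_y\leq C_n\mc E(y),\qquad\int_M\mc E\,dy=\vol(g')-\vol(g_0)\longrightarrow0 .
\ee
The equality holds because $F$ is equivariantly homotopic to the inclusion relative to the boundary.

\emph{Step 2: convergence in measure.} Put $\mc W(y)=\int|w_\theta(y)|\,dm_{Fy}$, which is a function on $M$. Consider a $g'$-geodesic $c:[0,l]\to\wt M$ ending on the boundary, with $l\leq t$. Along it $|w_\theta|\leq(n+1)t$. Since $m_x\leq e^{(n-1)d_0(x,x')}m_{x'}$, we get $m_{F(c(0))}\leq C_t\,\nu_{c(t')}$ for all $t'\in[0,l]$. Integrating $dw_\theta$ along $c$ and using \eqref{eq:hyp}, we find for almost every such geodesic
\[
\mc W(c(0))\leq C_t\int_0^l\mc E(c(t'))^{1/2}\,dt' .
\]
By invariance of the Liouville measure, $\int_{\{l_+'\leq t\}}\mc W\,d\mu'\to0$ for each fixed $t$.

By Lemma \ref{lem:lens}, $\mu'(l_+'>t)$ equals the corresponding quantity for $g_k$. Its upper limit is at most $\mu_{g_0}(l_+\geq t)$, which tends to $0$ as $t\to\infty$ by (P1). Therefore $|\{\mc W>\beta\}|\to0$ for every $\beta>0$.

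\emph{Step 3: uniform convergence.} The Lipschitz bounds give
\[
\mc W(y)\leq C_n\big(\mc W(z)+\wt d_{g'}(y,z)\big)\qquad\text{if }\wt d_{g'}(y,z)\leq1 .
\]
Suppose that $\mc W(y)\geq\beta$. Then $y$ is at distance at least $\beta/(n+1)$ from the boundary, and $\mc W\geq\beta/(2C_n)$ on a $g'$-ball about $y$ whose radius $r$ does not depend on $k$.

Nontrivial deck transformations move all points of $\HH^n$ by at least some fixed positive amount. Since $F$ is equivariant and $n$-Lipschitz, the same is true in $(\wt M,g')$, uniformly in $k$. After decreasing $r$, the ball therefore embeds in $M$. By (P2) and Croke's inequality, its volume is at least $c_nr^n$. For large $k$ this contradicts Step 2. Hence $\sup\mc W\to0$.

\emph{Step 4: the map $\iota$.} Let $y,z\in\wt M$ satisfy $\wt d_{g'}(y,z)\leq\operatorname{diam}(M,g_0)+1$, so that $d_0(Fy,Fz)$ is bounded. For all $\theta$,
\[
b_\theta(Fy)-b_\theta(Fz)\leq\wt d_{g'}(y,z)+|w_\theta(y)|+|w_\theta(z)| .
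\]
Given $\beta>0$, the left-hand side is at least $d_0(Fy,Fz)-\beta$ on a cap whose $m_{Fy}$-measure is bounded below in terms of $\beta$. Averaging over this cap and using Step 3, we get
\[
d_0(Fy,Fz)\leq\wt d_{g'}(y,z)+o(1),
\]
uniformly in such $y,z$.

Let $\iota$ be $F$ followed by the nearest-point projection of $\HH^n$ onto $\wt M$. This projection is equivariant and $1$-Lipschitz. So $\iota$ descends to a map of $M$, homotopic to the identity relative to $\partial M$ along geodesics. It satisfies \eqref{eq:close} with $\eps=o(1)$ for pairs at $g'$-distance at most $\operatorname{diam}(M,g_0)+1$. For all other pairs \eqref{eq:close} is trivial. This completes the proof.
\end{proof}

\begin{thebibliography}{BCG95}

\bibitem[BCG95]{BCG95} G.~Besson, G.~Courtois and S.~Gallot. Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative. \emph{Geom. Funct. Anal.} 5 (1995), 731--799.

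\bibitem[BI10]{BI10} D.~Burago and S.~Ivanov. Boundary rigidity and filling volume minimality of metrics close to a flat one. \emph{Ann. of Math.} 171 (2010), 1183--1211.

\bibitem[BI13]{BI13} D.~Burago and S.~Ivanov. Area minimizers and boundary rigidity of almost hyperbolic metrics. \emph{Duke Math. J.} 162 (2013), 1205--1248.

\bibitem[CDS00]{CDS00} C.~Croke, N.~Dairbekov and V.~Sharafutdinov. Local boundary rigidity of a compact Riemannian manifold with curvature bounded above. \emph{Trans. Amer. Math. Soc.} 352 (2000), 3937--3956.

\bibitem[CGL24]{CGL24} M.~Ceki\'c, C.~Guillarmou and T.~Lefeuvre. Local lens rigidity for manifolds of Anosov type. \emph{Anal. PDE} 17 (2024), 2737--2795.

\bibitem[Cro80]{Cro80} C.~Croke. Some isoperimetric inequalities and eigenvalue estimates. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 13 (1980), 419--435.

\bibitem[EL23]{EL23} A.~Erchenko and T.~Lefeuvre. Marked boundary rigidity for surfaces of Anosov type. arXiv:2305.06893.

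\bibitem[GM18]{GM18} C.~Guillarmou and M.~Mazzucchelli. Marked boundary rigidity for surfaces. \emph{Ergodic Theory Dynam. Systems} 38 (2018), 1459--1478.

\bibitem[Gui17]{Gui17} C.~Guillarmou. Lens rigidity for manifolds with hyperbolic trapped sets. \emph{J. Amer. Math. Soc.} 30 (2017), 561--599.

\bibitem[Iva13]{Iva13} S.~Ivanov. Local monotonicity of Riemannian and Finsler volume with respect to boundary distances. \emph{Geom. Dedicata} 164 (2013), 83--96.

\bibitem[Lef20]{Lef20} T.~Lefeuvre. Local marked boundary rigidity under hyperbolic trapping assumptions. \emph{J. Geom. Anal.} 30 (2020), 448--465. arXiv:1804.02143.

\bibitem[Mic81]{Mic81} R.~Michel. Sur la rigidit\'e impos\'ee par la longueur des g\'eod\'esiques. \emph{Invent. Math.} 65 (1981), 71--83.

\bibitem[PU05]{PU05} L.~Pestov and G.~Uhlmann. Two dimensional compact simple Riemannian manifolds are boundary distance rigid. \emph{Ann. of Math.} 161 (2005), 1093--1110.

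\bibitem[Rua22]{Rua22} Y.~Ruan. Filling volume minimality and boundary rigidity of metrics close to a negatively curved symmetric metric. arXiv:2201.09175.

\bibitem[Sha94]{Sha94} V.~Sharafutdinov. \emph{Integral geometry of tensor fields}. VSP, Utrecht, 1994.

\bibitem[SU05]{SU05} P.~Stefanov and G.~Uhlmann. Boundary rigidity and stability for generic simple metrics. \emph{J. Amer. Math. Soc.} 18 (2005), 975--1003.

\bibitem[SUV21]{SUV21} P.~Stefanov, G.~Uhlmann and A.~Vasy. Local and global boundary rigidity and the geodesic X-ray transform in the normal gauge. \emph{Ann. of Math.} 194 (2021), 1--95.

\bibitem[Yi26]{Yi26} Y.~Yi. Rigidity of simple Riemannian manifolds from semidefinite boundary Hessians of distance difference functions. arXiv:2612.02842.

\end{thebibliography}

\end{document}
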